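\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vbeta}{{\boldsymbol\beta}}
\newcommand{\vlambda}{{\boldsymbol\lambda}}
\newcommand{\Visit}{\mathsf{Visit}}
\newcommand{\Start}{\mathsf{Start}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\Grow}{\mathsf{Grow}}
\newcommand{\lfree}{\mathtt{free}}
\newcommand{\lin}{\mathtt{in}}
\newcommand{\lbarred}{\mathtt{barred}}
\newcommand{\lout}{\mathtt{out}}

\title{\bf No Degree Bound Is Needed:\\ An FPTAS on All Graphs Throughout the Lee--Yang Region}
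\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic FPTAS for the ferromagnetic Ising partition function on arbitrary graphs, with arbitrary edge activities, at every point of the Lee--Yang region. If the complex external fields satisfy $|\lambda_v|\le 1-\delta$, the running time is $(n/\eps)^{O(1/\delta)}$ times a fixed polynomial in the input length. The earlier algorithms of Liu, Sinclair and Srivastava and of Shao and Shi have the logarithm of the maximum degree in the exponent.

The main step is to approximate the first $k$ Taylor coefficients of the logarithm of the partition function within $\eta$ in time $2^{O(k)}\mathrm{poly}(n/\eta)$. We express these coefficients through a random recursive procedure that touches few distinct vertices at any temperature, and then derandomize the procedure. This also gives an FPTAS on the boundary of the region for instances whose zeros stay away from the point of evaluation. For every zero-field instance it gives a factor $\exp(O(n/\log n))$ in polynomial time. An unconditional FPTAS at zero field remains open.
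\end{abstract}

\section{Introduction}

A deterministic algorithm for a counting problem is a \emph{fully polynomial-time approximation scheme} (FPTAS) if it achieves relative error $\eps$ in time polynomial in $1/\eps$ and the input length. The two main sources of such algorithms are Weitz's correlation decay method~\cite{Wei06} and Barvinok's interpolation method~\cite{Bar16}, as implemented by Patel and Regts~\cite{PR17}. Both enumerate connected structures of size $O(\log(n/\eps))$ in an $n$-vertex graph. When the maximum degree is $\Delta$, this costs $(n/\eps)^{O(\log\Delta)}$, which is polynomial only for bounded $\Delta$.

The ferromagnetic Ising model is a basic example. For a graph $G=(V,E)$ with edge activities $\beta_e\ge1$ and external fields $\lambda_v\in\C$, its partition function is
\[
Z_G(\vbeta,\vlambda)=\sum_{\sigma:V\to\{+,-\}}\ \prod_{uv\in E:\,\sigma_u=\sigma_v}\beta_{uv}\prod_{v:\,\sigma_v=+}\lambda_v .
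\]
For fields in $[0,1]$, the randomized algorithm of Jerrum and Sinclair~\cite{JS93} runs in polynomial time on all graphs. Deterministic algorithms rest on the Lee--Yang theorem~\cite{LY52}, by which $Z_G\ne0$ when all $|\lambda_v|<1$. Liu, Sinclair and Srivastava~\cite{LSS19} used interpolation to obtain running time $(n/\eps)^{O((\log\Delta)/\delta)}$ for $|\lambda|\le1-\delta$. Shao and Shi~\cite{SS25} covered the same region with edge-deletion ratios and the self-avoiding walk tree, in time $(|E|/\eps)^{O(\log\Delta)}$ for fixed $\beta$ and $\lambda$. On general graphs both bounds are quasi-polynomial.

Yin and Zhang~\cite{YZ26} recently removed the degree from the exponent for several models in their uniqueness regimes. Their Ising result is for zero field and, on the ferromagnetic side, $\beta\le(\Delta-\delta)/(\Delta-2+\delta)$. They first give an FPTAS under a high-temperature condition and then extrapolate. For the Ising model with fields in $[0,1]$, that condition requires $\sum_{u}(1-1/\beta_{uv})\le1/50$ at every vertex $v$, however strong the field is. The Lee--Yang theorem places no restriction on the temperature. \emph{Is there an FPTAS in the whole Lee--Yang region with no restriction on either the degrees or the temperature?} We show that there is.

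\subsection*{Our contributions}

Edge activities are rational, fields have rational real and imaginary parts, and both are part of the input. We write $n=|V|\ge2$, and $L\ge n$ for the input length. Running times count bit operations, and the constants implied in our bounds are absolute.

\begin{theorem}[FPTAS on all graphs]\label{thm:main}
There is a deterministic algorithm that, given $\delta,\eps\in(0,1)$, a graph $G$, activities $\beta_e\ge1$ and complex fields with $|\lambda_v|\le1-\delta$, computes $\hat Z$ with
\[
|\hat Z-Z_G(\vbeta,\vlambda)|\le\eps\,|Z_G(\vbeta,\vlambda)|
\]
in time $(n/\eps)^{O(1/\delta)}L^{O(1)}$.
\end{theorem}

The exponent depends neither on the degrees nor on the edge activities. Exchanging the two spins gives the same result when all $|\lambda_v|\ge1/(1-\delta)$.

On the unit circle, Buys, Galanis, Patel and Regts~\cite[Theorem~1(a)]{BGPR22} proved the following: if $\Delta\ge3$, $\beta\ge\Delta/(\Delta-2)$ is rational, and $\lambda\in\mathbb{Q}(i)\setminus\{\pm1\}$ has modulus $1$, then approximating $|Z_G(\beta,\lambda)|$ within a factor $1.001$ is \#P-hard on graphs of maximum degree at most $\Delta$. Taking $\Delta$ large, we obtain a classification for general graphs.

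\begin{corollary}
Fix a rational $\beta>1$ and $\lambda\in\mathbb{Q}(i)\setminus\{\pm1\}$. On the class of all graphs, $Z_G(\beta,\lambda)$ has an FPTAS if $|\lambda|\ne1$, and is \#P-hard to approximate if $|\lambda|=1$.
\end{corollary}

We deduce Theorem~\ref{thm:main} from a statement in which only the distance to the nearest zero of the given instance matters. It allows fields on the unit circle, including the zero-field case $\lambda_v\equiv1$.

\begin{theorem}[FPTAS from a local zero-free disk]\label{thm:gap}
The conclusion of Theorem~\ref{thm:main} holds for all inputs such that $\beta_e\ge1$, $|\lambda_v|\le1$, and $Z_G(\vbeta,z\vlambda)\ne0$ whenever $|z-1|<\delta$.
\end{theorem}

A full derandomization of~\cite{JS93} would have to treat zero field with no hypothesis on the zeros. This is open even for bounded degree at the tree uniqueness threshold~\cite{Mia26}, and we do not resolve it. We do obtain a subexponential factor for every instance.

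\begin{theorem}[Real fields, including zero field]\label{thm:zero}
Given a graph $G$, activities $\beta_e\ge1$, fields $\lambda_v\in[0,1]$ and an integer $k\ge2$, one can deterministically compute $\log Z_G(\vbeta,\vlambda)$ within additive error $11n/k$ in time $2^{O(k)}L^{O(1)}$. In particular, for every fixed $c>0$, a factor $\exp(cn/\log n)$ is achievable in polynomial time.
\end{theorem}

All of these algorithms come from one result on Taylor coefficients, whose proof makes no use of zero-freeness.

\begin{theorem}[Taylor coefficients]\label{thm:coef}
Let $\beta_e\ge1$ and $|\lambda_v|\le1$, and write
\[
\log\frac{Z_G(\vbeta,z\vlambda)}{Z_G(\vbeta,\mathbf 0)}=\sum_{r\ge1}a_rz^r .
\]
Given $k\ge1$ and $\eta\in(0,1)$, one can deterministically compute $a_1,\dots,a_k$ within additive error $\eta$ in time $2^{O(k)}(L/\eta)^{O(1)}$.
\end{theorem}

The proof has to handle two kinds of large degree together. Many weak edges produce too many small clusters to enumerate. Many strong edges produce dense clusters, such as cliques, which have substantial weight although their proper subsets have almost none.

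We first express $a_r$ through a random depth-first exploration. In a dense cluster it may look at the same vertices many times, but each look at a \emph{new} vertex carries a constant probability of ending the run. The number of distinct vertices touched therefore has a geometric tail, uniformly in the graph and the activities. With its random choices fixed, each subroutine of the exploration can then be cut down to a shallow decision tree that reads and rewrites vertex labels. Working from the bottom up, we replace the random choices of each subroutine by a short list of such trees. The rest of the run can hardly notice the replacement, since it too touches few vertices.

The closest earlier technique is that of Yin and Zhang~\cite{YZ26}, who keep a dynamic program small by repeated greedy compression in a Hilbert space. We use the same kind of greedy step (Lemma~\ref{lem:thin}), a deterministic form of Maurey's empirical method~\cite{Pis81}. They compress messages of the tree recursion and control the error by high-temperature contraction. We compress decision trees and control the error by a hybrid argument, which needs no contraction. Preserving a weighted family against all small continuations is also the idea of representative weight functions~\cite{LSZ21}. Local samplers were derandomized by exhaustive enumeration in~\cite{FGWWY23}, and the recursion behind our estimator is the Gruber--Kunz recursion for subset polymers~\cite{GK71}.

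\subsection*{Organization}

Section~\ref{sec:pre} fixes notation and derives the polymer recursion. Section~\ref{sec:est} constructs the estimator. Section~\ref{sec:derand} derandomizes it and proves Theorem~\ref{thm:coef}. Section~\ref{sec:fptas} combines this with the Lee--Yang theorem to prove Theorems~\ref{thm:main}, \ref{thm:gap} and~\ref{thm:zero}.

\section{Preliminaries}\label{sec:pre}

\subsection{Ising model}

Let $V=\{1,\dots,n\}$, and assume from now on that $|\lambda_v|\le1$ for all $v$. Put $b_{uv}=1/\beta_{uv}$ if $uv\in E$, and $b_{uv}=1$ otherwise, including when $u=v$. For disjoint $S,S'\subseteq V$ define
\[
b(S,S')=\prod_{u\in S,\,v\in S'}b_{uv},\qquad w(S)=b(S,V\setminus S),\qquad \lambda^S=\prod_{v\in S}\lambda_v .
\]
Identifying a configuration with its set of $+$ vertices gives
\[
Z_G(\vbeta,z\vlambda)=f(z)\prod_{e\in E}\beta_e,\qquad\text{where}\quad f(z)=\sum_{S\subseteq V}w(S)\lambda^Sz^{|S|}.
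\]
Thus $f(0)=1$ and $\log f(z)=\sum_{r\ge1}a_rz^r$ near $0$.

\begin{theorem}[Lee--Yang~\cite{LY52}]\label{thm:LY}
If $\beta_e\ge1$ for all $e$ and $|x_v|<1$ for all $v$, then $Z_G(\vbeta,\boldsymbol x)\ne0$.
\end{theorem}

Hence $f$ has no zero in the open unit disk. Allowing some $\zeta_i$ to be $0$, we can write
\begin{equation}\label{eq:roots}
f(z)=\prod_{i=1}^n(1-\zeta_iz),\qquad|\zeta_i|\le1,\qquad a_r=-\frac1r\sum_{i=1}^n\zeta_i^r .
\end{equation}

\subsection{Polymer recursion}

For $A\subseteq V$, let $f_A(z)$ be the part of the sum defining $f$ in which $S\cap A=\varnothing$. Its constant term is $1$. For $v\notin A$ define the formal power series
\[
P_v^A=1-\frac{f_{A\cup\{v\}}}{f_A}.
\]
This is the marginal of the spin $+$ at $v$ when $A$ is pinned to $-$. Since $zf'=\sum_v(f-f_{\{v\}})$, we have
\begin{equation}\label{eq:ar}
a_r=\frac1r\sum_{v\in V}[z^r]P_v^{\varnothing}.
\end{equation}

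Let $\Gamma$ be the random graph on $V$ that contains each pair $uv$ independently with probability $1-b_{uv}^2$. For nonempty $C\subseteq V$ put
\[
\xi(C)=w(C)\Pr[\,\Gamma[C]\text{ is connected}\,].
\]

\begin{lemma}\label{lem:polymer}
For $v\notin A$,
\[
P_v^A=\sum_{C:\ v\in C\subseteq V\setminus A}\xi(C)\,\lambda^Cz^{|C|}\,\frac{f_{A\cup C}}{f_A}.
\]
\end{lemma}

\begin{proof}
Let $v\in S$. Summing over the possible components of $v$ in $\Gamma[S]$ gives
\[
1=\sum_{C:\ v\in C\subseteq S}\Pr[\,\Gamma[C]\text{ is connected}\,]\;b(C,S\setminus C)^2 .
\]
Multiply by $w(S)$ and use $w(S)\,b(C,S\setminus C)^2=w(C)\,w(S\setminus C)$. This gives $w(S)=\sum_C\xi(C)w(S\setminus C)$. Now multiply by $\lambda^Sz^{|S|}$ and sum over all $S$ with $v\in S\subseteq V\setminus A$. The result is $f_A-f_{A\cup\{v\}}=\sum_C\xi(C)\lambda^Cz^{|C|}f_{A\cup C}$, and we divide by $f_A$.
\end{proof}

\section{A local estimator for the Taylor coefficients}\label{sec:est}

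\subsection{The exploration procedure}

A \emph{state} $\tau$ gives each vertex a label from $Q=\{\lfree,\lin,\lbarred,\lout\}$. The vertices labelled $\lin$ form the part of the polymer $C$ found so far. Those labelled $\lbarred$ may not join it, and those labelled $\lout$ form the pinned set $A$. Let $\tau_A$ be the state that is $\lout$ on $A$ and $\lfree$ elsewhere. Let $\tau^{\downarrow}$ be obtained from $\tau$ by changing every $\lin$ to $\lout$ and every $\lbarred$ to $\lfree$.

A run also maintains a \emph{weight} $c$, a \emph{size} $j$ and a \emph{cost} $s$, initially $(c,j,s)=(1,0,0)$. They never influence the course of the run. The procedure $\Visit(v)$ executes
\[
\Start(v),\ \Test(v,1),\ \Test(v,2),\ \dots,\ \Test(v,n)
\]
in this order. All random choices are independent, and an abort ends the entire run.

\medskip
\noindent\textbf{Procedure $\Start(v)$.}
\begin{enumerate}
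\item Read the label of $v$, and abort unless it is $\lfree$. Multiply $c$ by $\lambda_v$, and add $1$ to both $j$ and $s$.
\item With probability $1/2$ do nothing. With probability $3/8$ abort. With probability $1/8$ negate $c$ and make a \emph{side call}: save the state $\tau$, run $\Visit(v)$ from $\tau^{\downarrow}$, and restore the state $\tau$. The changes to $c,j,s$ are kept.
\item Label $v$ as $\lin$.
\end{enumerate}

\noindent\textbf{Procedure $\Test(v,u)$.} With $b=b_{uv}$, draw an action from the distribution
\[
\textit{skip}:\ b^2,\qquad \textit{bar}:\ b(1-b),\qquad \textit{join}:\ \frac{1-b^2}{4},\qquad \textit{quit}:\ \frac{(1-b)(3-b)}{4}.
\]
On \textit{skip}, do nothing. Otherwise read the label of $u$, and do nothing if it is $\lin$. In the remaining case the test is called \emph{effective}, and the action is carried out.
\begin{itemize}
\item \textit{bar}: add $1$ to $s$, and label $u$ as $\lbarred$ if it is $\lfree$.
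\item \textit{join}: call $\Visit(u)$.
\item \textit{quit}: abort.
\end{itemize}

A run is \emph{successful} if it terminates without aborting. It \emph{touches} a vertex when it reads the label of that vertex, whether or not this happens inside a side call. Forming $\tau^\downarrow$ and restoring a state do not count as touching. Note that always $|c|\le1$ and $j\le s$.

\subsection{The estimator is unbiased}

For $v\notin A$ define
\[
\Phi_v^A=\sum\Pr[\text{run}]\cdot c\,(8z)^j,
\]
where the sum is over the successful runs of $\Visit(v)$ from $\tau_A$, and $c,j$ are the final values. There are finitely many such runs of each size, so $\Phi_v^A$ is a formal power series.

\begin{lemma}\label{lem:unbiased}
For all $A\subseteq V$ and $v\notin A$, we have $\Phi_v^A=4P_v^A$.
\end{lemma}

\begin{proof}
Both sides vanish modulo $z$. Assume that they agree modulo $z^t$ for all $A$ and $v$. We show that they agree modulo $z^{t+1}$.

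Call a step \emph{main} if it is not inside a side call. In a successful run, the main executions of $\Start$ are at distinct vertices $u_1=v,u_2,\dots,u_m$, in this order. They form a set $C\subseteq V\setminus A$. At step~2 of $\Start(u_i)$ we have $\tau^\downarrow=\tau_{A_i}$, where $A_i=A\cup\{u_1,\dots,u_{i-1}\}$. This step leaves the state unchanged. So, for fixed actions of the main tests, we can sum over its outcomes separately, obtaining the factor
\[
\frac12-\frac18\Phi_{u_i}^{A_i}\equiv\frac12\bigl(1-P_{u_i}^{A_i}\bigr)=\frac12\cdot\frac{f_{A_i\cup\{u_i\}}}{f_{A_i}}\pmod{z^t}.
\]
The product over $i$ telescopes to $2^{-m}f_{A\cup C}/f_A$, whatever the order of the $u_i$. The main executions of step~1 contribute $\lambda^C(8z)^m$, with $m\ge1$. Therefore
\begin{equation}\label{eq:phi}
\Phi_v^A\equiv\sum_{C:\ v\in C\subseteq V\setminus A}p(C)\,4^{|C|}\lambda^Cz^{|C|}\frac{f_{A\cup C}}{f_A}\pmod{z^{t+1}},
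\end{equation}
where $p(C)$ is the probability that the procedure with step~2 omitted succeeds and visits exactly $C$.

To compute $p(C)$, we sort the tests $\Test(v',u)$ in such a run into three types.
\begin{itemize}
\item The vertex $u$ is already $\lin$. No action has any effect, so the test contributes a factor $1$.
\item The vertex $u$ is not in $C$. The action must be \textit{skip} or \textit{bar}, and the choice between them does not affect which later actions are allowed. The test contributes $b_{uv'}$. There is exactly one such test for each $v'\in C$ and $u\notin C$, so together they contribute $w(C)$.
\item The vertex $u$ is in $C$ but is not yet $\lin$. The action must be \textit{skip} or \textit{join}, since a barred vertex cannot be visited later.
\end{itemize}
Each pair of vertices has at most one test of the third type. Read \textit{join} as the presence of the pair in $\Gamma$, and \textit{skip} as its absence. The allowed sequences of actions of the third type are then exactly the histories of a depth-first search of $\Gamma[C]$ from $v$ that reach all of $C$. Each has $|C|-1$ joins, and each join carries an extra factor $1/4$. Hence $p(C)=4^{1-|C|}\xi(C)$. By Lemma~\ref{lem:polymer}, the right side of~\eqref{eq:phi} is $4P_v^A$.
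\end{proof}

\subsection{Few vertices are touched}

Fix integers $K\ge k\ge1$. For $1\le r\le k$, run $\Visit(v)$ from $\tau_\varnothing$ and put
\[
X_{v,r}=c\cdot\one[\text{the run is successful},\ j=r,\ s\le K].
\]

\begin{lemma}\label{lem:tail}
We have $\bigl|\E X_{v,r}-4\cdot8^{-r}[z^r]P_v^\varnothing\bigr|\le(3/4)^{K-k}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:unbiased} and $|c|\le1$, the left side is at most the probability of a successful run with $j=r$ and $s>K$. Such a run has more than $K-k$ effective tests, and none of them draws \textit{quit}. Given the past, and given that a test is effective, it draws \textit{quit} with probability
\[
\frac{(1-b)(3-b)}{4(1-b^2)}=\frac{3-b}{4(1+b)}\ge\frac14 .
\]
So the probability of getting through $K-k$ effective tests without drawing \textit{quit} is at most $(3/4)^{K-k}$.
\end{proof}

\begin{lemma}\label{lem:touch}
In a run from $\tau_\varnothing$, every vertex not yet touched is $\lfree$. A successful run from $\tau_\varnothing$ of cost $s$ touches at most $s$ distinct vertices.
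\end{lemma}

\begin{proof}
The procedures relabel only vertices they have touched, and $\tau\mapsto\tau^\downarrow$ preserves the label $\lfree$. So an untouched vertex is $\lfree$ in the current state and in all saved states. The first touch of a vertex $u$ is therefore in $\Start(u)$ or in an effective test of $u$. In a successful run, that test draws \textit{bar} or leads to $\Start(u)$. In each case one unit of cost is incurred at $u$.
\end{proof}

\section{Derandomizing the estimator}\label{sec:derand}

\subsection{Seeds and their tables}

We first break the recursion into small pieces. For $1\le d\le k$ and $v\in V$, let $\Grow_d(v,0)$ execute $\Start(v)$. For $1\le u\le n$, let $\Grow_d(v,u)$ call $\Grow_d(v,u-1)$ and then execute $\Test(v,u)$. Inside these procedures, each call $\Visit(u')$ is replaced by $\Grow_{d-1}(u',n)$ if $d>1$, and by an abort if $d=1$.

Thus $\Grow_k(v,n)$ is $\Visit(v)$ with nesting depth limited to $k$. The two have the same successful runs of size at most $k$, so we may define $X_{v,r}$ using $\Grow_k(v,n)$. List the $M=kn(n+1)$ procedures $\Grow_d(v,u)$ as $\Pi_1,\dots,\Pi_M$, in nondecreasing lexicographic order of $(d,u)$. Each $\Pi_h$ makes one random choice of its own, with at most four outcomes and with a law that does not depend on the state. It contains at most two calls, each to an earlier procedure.

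A \emph{seed} of $\Pi_h$ consists of an outcome of its random choice together with a seed for each call it contains. Given a seed and an initial state, the run is deterministic.

\begin{definition}[Records and tables]
Run a seed $T$ from an arbitrary state $\tau$, with $(c,j,s)$ initially $(1,0,0)$. Suppose that the run succeeds with cost at most $K$, that the set $D$ of touched vertices has $|D|\le K$, and that the final state is $\tau'$. The \emph{record} of this run is
\[
R=(D,\ \tau|_D,\ \tau'|_D,\ c,\ j,\ s).
\]
Other runs have no record. The \emph{table} of $T$ is the set of all its records.
\end{definition}

A seed may be very long, but the algorithm will store only its table.

\begin{lemma}\label{lem:table}
Let $T$ be a seed.
\begin{enumerate}
\item If the run from $\tau$ has a record with vertex set $D$, then $\tau'=\tau$ outside $D$, and every initial state that agrees with $\tau$ on $D$ gives the same record.
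\item The table of $T$ has at most $4^K$ records.
\item The table can be computed in time $2^{O(K)}L^{O(1)}$ from the outcome of the random choice and the tables of the seeds of the calls.
\end{enumerate}
\end{lemma}

\begin{proof}
Side calls restore the state, so untouched vertices end with their initial labels. The map $\tau\mapsto\tau^\downarrow$ acts on each vertex separately. Hence the label read at a vertex $u$ is determined by the initial label $\tau_u$ and the course of the run so far. The run can therefore be simulated by a $4$-ary decision tree that queries $\tau_u$ when $u$ is first touched. This proves (1). Records correspond to leaves of depth at most $K$, and there are at most $4^K$ such leaves. This proves (2).

For (3), note that if a run has a record, then so does every call it executes. Choose at most one record from each of the given tables. Let $D'$ consist of their vertex sets and the one vertex that the procedure itself may read, so that $|D'|\le2K+1$. For each labelling of $D'$, extended by $\lfree$, simulate the procedure, looking up each call in its table. Discard the simulation if a lookup finds no matching record, and otherwise keep the resulting record if there is one. By (1), these $2^{O(K)}$ simulations produce exactly the records of $T$. Each weight is, up to sign, a product of at most $K$ fields, so it has $O(KL)$ bits.
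\end{proof}

\subsection{Compressing a list of seeds}

The following tests describe what the rest of a run can learn about one call.

\begin{definition}[Probes]
A \emph{probe} is a tuple $y=(W,\alpha,\alpha',j_y,s_y)$, where $W\subseteq V$, $|W|\le K$, $\alpha,\alpha'\in Q^W$, and $j_y,s_y$ are integers. Run a seed $T$ from the state that equals $\alpha$ on $W$ and is $\lfree$ elsewhere. If the run has a record of size $j_y$ and cost $s_y$, and its final state equals $\alpha'$ on $W$, let $g_y(T)$ be its weight. Otherwise let $g_y(T)=0$.
\end{definition}

There are at least $\binom nK$ probes, too many to examine one by one. However, they are all linear functionals of small norm in a single sparse encoding of the seed.

\begin{lemma}\label{lem:factor}
There are vectors $\phi(T)$ and $\psi(y)$, on a common index set, such that
\[
g_y(T)=\sum_\iota\phi_\iota(T)\psi_\iota(y),\qquad\|\phi(T)\|_2\le8^K,\qquad\|\psi(y)\|_2\le5^K .
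\]
The vector $\phi(T)$ has at most $8^K$ nonzero entries, and they can be computed from the table of $T$ in time $2^{O(K)}L^{O(1)}$.
\end{lemma}

\begin{proof}
Encode records and probes by words indexed by $V$ over the alphabet $Q^2\cup\{*\}$. For a record $R$, let $x^R_v$ be the pair of initial and final labels of $v$ if $v\in D_R$, and $*$ otherwise. For a probe, let $y_v=(\alpha_v,\alpha'_v)$ if $v\in W$, and $*$ otherwise. For $(q,q'),\omega,\omega'\in Q^2$ define
\[
\kappa(*,*)=1,\quad\kappa((q,q'),*)=\one[q=\lfree],\quad\kappa(*,(q,q'))=\one[q=q'],\quad\kappa(\omega,\omega')=\one[\omega=\omega'].
\]
By Lemma~\ref{lem:table}(1), summing over the table of $T$,
\begin{equation}\label{eq:gy}
g_y(T)=\sum_Rc_R\,\one[(j_R,s_R)=(j_y,s_y)]\prod_{v\in V}\kappa(x^R_v,y_v).
\end{equation}
For letters $a,a'$ put $\gamma(a,a')=\kappa(a,a')-\kappa(a,*)\kappa(*,a')$. Then $|\gamma|\le1$, and $\gamma$ vanishes if either argument is $*$. Expanding the product gives
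\begin{equation}\label{eq:expand}
\prod_{v\in V}\kappa(x^R_v,y_v)=\sum_{B\subseteq D_R\cap W}\ \prod_{v\in B}\gamma(x^R_v,y_v)\prod_{v\notin B}\kappa(x^R_v,*)\,\kappa(*,y_v).
\end{equation}
Take as indices the tuples $\iota=(B,\omega,j,s)$ with $B\subseteq V$, $\omega\in(Q^2)^B$ and $0\le j,s\le K$. Set
\begin{align*}
\phi_\iota(T)&=\sum_Rc_R\,\one\bigl[(j_R,s_R)=(j,s),\ B\subseteq D_R,\ x^R|_B=\omega\bigr]\prod_{v\notin B}\kappa(x^R_v,*),\\
\psi_\iota(y)&=\one\bigl[(j_y,s_y)=(j,s),\ B\subseteq W\bigr]\prod_{v\in B}\gamma(\omega_v,y_v)\prod_{v\notin B}\kappa(*,y_v).
\end{align*}
The identity follows from~\eqref{eq:gy} and~\eqref{eq:expand}. Each of the at most $4^K$ records contributes to at most $2^K$ entries of $\phi(T)$, each time by a number of modulus at most $1$. This gives the claims about $\phi(T)$. The vector $\psi(y)$ has at most $\sum_{B\subseteq W}16^{|B|}\le17^K$ nonzero entries, all of modulus $1$. So $\|\psi(y)\|_2\le5^K$.
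\end{proof}

\begin{lemma}[Compression]\label{lem:thin}
Let $\mu$ be a distribution on seeds, given as a list of tables with rational probabilities, and let $N\ge1$. One can deterministically select seeds $T_1,\dots,T_N$ from the list, with repetitions allowed, so that every probe $y$ satisfies
\[
\Bigl|\frac1N\sum_{i=1}^Ng_y(T_i)-\E_{T\sim\mu}\,g_y(T)\Bigr|\le\frac{2\cdot40^K}{\sqrt N}.
\]
The running time is polynomial in $N$, $2^K$, $L$ and the length of the description of $\mu$.
\end{lemma}

\begin{proof}
Put $\bar\phi=\E_\mu\,\phi(T)$ and $e_i=\sum_{i'\le i}(\phi(T_{i'})-\bar\phi)$, with $e_0=0$. The quantity $\operatorname{Re}\langle e_{i-1},\phi(T)-\bar\phi\rangle$ has mean $0$ under $\mu$. By scanning the list we can thus choose $T_i$ for which it is at most $0$. Then
\[
\|e_i\|_2^2\le\|e_{i-1}\|_2^2+(2\cdot8^K)^2,
\]
so $\|e_N/N\|_2\le2\cdot8^K/\sqrt N$. Lemma~\ref{lem:factor} and the Cauchy--Schwarz inequality give the bound. All vectors are stored sparsely, and the arithmetic is exact, over a common denominator of polynomial bit length.
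\end{proof}

\subsection{The algorithm and its error}

The algorithm constructs a list $\mathcal S_h$ of $N$ seeds of $\Pi_h$, for $h=1,\dots,M$ in turn.
\begin{enumerate}
\item Form the following distribution $\mu_h$ on seeds of $\Pi_h$. The random choice of $\Pi_h$ has its true law. For each call to an earlier procedure $\Pi_i$, the seed is drawn independently and uniformly from $\mathcal S_i$.
\item Compute the tables of these at most $4N^2$ seeds by Lemma~\ref{lem:table}(3).
\item Apply Lemma~\ref{lem:thin} to $\mu_h$, and let $\mathcal S_h$ be the result.
\end{enumerate}
Finally, let $\hat X_{v,r}$ be the average of $X_{v,r}$ over the list constructed for $\Grow_k(v,n)$. By Lemma~\ref{lem:touch}, a run with $X_{v,r}\ne0$ has a record, so $\hat X_{v,r}$ can be read from the tables.

\begin{lemma}\label{lem:hybrid}
For all $v\in V$ and $1\le r\le k$,
\[
|\hat X_{v,r}-\E X_{v,r}|\le\frac{2MK(K+1)\,160^K}{\sqrt N}.
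\]
\end{lemma}

\begin{proof}
Write $X=X_{v,r}$. For $0\le h\le M$, let $H_h$ be the following experiment. Run $\Grow_k(v,n)$ from $\tau_\varnothing$. Procedures $\Pi_i$ with $i>h$ make their own choices at random. A call to $\Pi_i$ with $i\le h$, including the initial call, is executed with a fresh uniform seed from $\mathcal S_i$, which then governs everything nested inside that call. The mean of $X$ is $\E X_{v,r}$ in $H_0$ and $\hat X_{v,r}$ in $H_M$. Every run in these experiments follows the rules of Section~\ref{sec:est}, so Lemma~\ref{lem:touch} applies to it.

\emph{Reduction to one call.} The experiments $H_{h-1}$ and $H_h$ differ only in the calls to $\Pi_h$. These receive fresh seeds from $\mu_h$ in $H_{h-1}$, and from $\mathcal S_h$ in $H_h$. They are not nested in one another, and each completed call has cost at least $1$. If a $(K+1)$st call occurs, then $X=0$ whatever happens afterwards. We may therefore pass from $H_{h-1}$ to $H_h$ by changing the laws of the first $K$ of these seeds, one at a time. It suffices to show that each change moves the mean of $X$ by at most $(K+1)4^K\cdot2\cdot40^K/\sqrt N$.

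Let $T$ be the seed whose law is changed. Suppose that the choices or seeds for each procedure are drawn in advance, as an independent sequence to be used in order, and fix all of them except $T$. If the run never reaches the call that uses $T$, then $X$ does not depend on $T$. Otherwise, let $\tau$ be the state at the start of that call, let $W_0$ be the set of vertices touched so far, and let $(c_0,j_0,s_0)$ be the current weight, size and cost. These do not depend on $T$, and neither do the pending calls or the saved states. By Lemma~\ref{lem:touch}, $\tau$ is $\lfree$ outside $W_0$.

\emph{The rest of the run is a combination of probes.} If the call returns, the remainder of the run depends on $T$ only through the returned state $\tau'$. As in Lemma~\ref{lem:table}, the remainder can be simulated by a $4$-ary decision tree that queries $\tau'$. We let this tree first query all of $W_0$, and then query each further vertex when the remainder first touches it. The tree does not depend on $T$.

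Consider the leaves $\ell$ of depth at most $K$ at which the remainder succeeds. There are at most $4^K$ of them. Each determines a queried set $W_\ell\supseteq W_0$, answers $\alpha'_\ell\in Q^{W_\ell}$, and the contribution $(c_\ell,j_\ell,s_\ell)$ of the remainder. We claim that
\begin{equation}\label{eq:context}
X=\sum_\ell\ \sum_{s=0}^{K-s_0-s_\ell}c_0c_\ell\;g_{y(\ell,s)}(T),\qquad y(\ell,s)=\bigl(W_\ell,\ \tau|_{W_\ell},\ \alpha'_\ell,\ r-j_0-j_\ell,\ s\bigr).
\end{equation}
Since $W_\ell\supseteq W_0$, every one of these probes runs $T$ from $\tau$. A term can be nonzero only if the call returns, $\ell$ is the leaf reached by $\tau'$, and $s$ is the cost of the call. So at most one term is nonzero. If one is, then the whole run succeeds with size $r$ and cost at most $K$, and that term equals $X$. Conversely, if $X\ne0$, then the whole run touches at most $K$ vertices by Lemma~\ref{lem:touch}. The call then has a record, the leaf reached has depth at most $K$, and the corresponding term appears in the sum. This proves~\eqref{eq:context}.

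The sum has at most $(K+1)4^K$ terms, and $|c_0c_\ell|\le1$. Applying Lemma~\ref{lem:thin} to each term and averaging over the fixed randomness gives the required bound for one change. There are $MK$ changes in all.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coef}]
Put
\[
\eta'=\frac{\eta}{n\,8^k},\qquad K=k+\bigl\lceil\log_{4/3}(1/\eta')\bigr\rceil,\qquad N=\bigl\lceil2MK(K+1)160^K/\eta'\bigr\rceil^2 ,
\]
and output $\hat a_r=\frac{8^r}{4r}\sum_v\hat X_{v,r}$ for $1\le r\le k$. By Lemmas~\ref{lem:tail} and~\ref{lem:hybrid}, each $\hat X_{v,r}$ is within $2\eta'$ of $4\cdot8^{-r}[z^r]P_v^\varnothing$. By~\eqref{eq:ar},
\[
|\hat a_r-a_r|\le\frac{8^r}{4r}\cdot2n\eta'\le\eta .
\]
The algorithm has $M$ stages, each handling at most $4N^2$ tables. Bit lengths do not grow from stage to stage. Indeed, every weight in a table is a signed product of at most $K$ fields, and every probability in $\mu_h$ is a probability from $\Start$ or $\Test$ divided by $1$, $N$ or $N^2$. The total time is thus polynomial in $M$, $N$, $2^K$ and $L$. Since $K=O(k+\log(n/\eta))$, it is $2^{O(k)}(L/\eta)^{O(1)}$.
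\end{proof}

\section{FPTAS for the ferromagnetic Ising model}\label{sec:fptas}

\subsection{Averaged truncations of the series}

Under the hypothesis of Theorem~\ref{thm:gap}, $f$ may have zeros on the unit circle, and then $\sum_r a_r$ converges slowly. Averaging over the point of truncation restores geometric convergence. Let $m=\lceil16/\delta\rceil$, and let $J$ be the sum of $t\ge1$ independent uniform elements of $\{1,\dots,m\}$. Put $q_r=\Pr[J\ge r]$. We write $\log f(1)=\sum_i\log(1-\zeta_i)$, with principal branches.

\begin{lemma}\label{lem:trunc}
If $f(z)\ne0$ whenever $|z-1|<\delta$, then
\[
\Bigl|\log f(1)-\sum_{r=1}^{mt}q_ra_r\Bigr|\le n\,2^{1-t}.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be one of the numbers in~\eqref{eq:roots}. The hypothesis gives $|1-\zeta|\ge\delta|\zeta|$. As also $|1-\zeta|\ge1-|\zeta|$, we have $|1-\zeta|\ge\delta/2$. For $x\in[0,1]$ we have $|1-x\zeta|\ge1-x$, and hence $|1-\zeta|\le|1-x\zeta|+(1-x)\le2|1-x\zeta|$. Thus
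\begin{equation}\label{eq:dist}
|1-x\zeta|\ge\max\{1-x,\ \delta/4\}.
\end{equation}
Let $U(z)=(z+z^2+\dots+z^m)/m$. Summing the geometric series gives
\[
|U(x\zeta)|\le\frac{2}{m\,|1-x\zeta|}\le\frac12 .
\]
Moreover,
\[
\sum_{r=1}^{mt}q_rz^{r-1}=\E\,\frac{1-z^J}{1-z}=\frac{1-U(z)^t}{1-z}.
\]
Integrating along the segment from $0$ to $\zeta$ and using~\eqref{eq:dist}, we obtain
\[
\Bigl|\log(1-\zeta)+\sum_{r=1}^{mt}q_r\frac{\zeta^r}{r}\Bigr|
\le\int_0^1\frac{|U(x\zeta)|^t}{|1-x\zeta|}\,dx
\le2^{1-t}\cdot\frac2m\int_0^1\frac{dx}{|1-x\zeta|^2}
\le2^{1-t}\cdot\frac2m\cdot\frac8\delta\le2^{1-t}.
\]
Summing over $\zeta_1,\dots,\zeta_n$ proves the lemma.
\end{proof}

\subsection{Accuracy and running time}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Take $t=\lceil\log_2(16n/\eps)\rceil$ and $k=mt=O(\delta^{-1}\log(n/\eps))$. Apply Theorem~\ref{thm:coef} with $\eta=\eps/(8k)$, compute the $q_r$ exactly from $U(z)^t$, and put $\hat F=\sum_{r\le k}q_r\hat a_r$. Since $0\le q_r\le1$, Lemma~\ref{lem:trunc} gives $|\hat F-\log f(1)|\le\eps/4$.

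By~\eqref{eq:roots}, $|\hat F|\le nk+1$. We can therefore evaluate $e^{\hat F}$ to relative error $\eps/4$ with polynomial overhead. Multiplying by $\prod_e\beta_e$ gives an estimate of $Z_G(\vbeta,\vlambda)$ with relative error at most $(1+\eps/4)e^{\eps/4}-1\le\eps$. The running time is $2^{O(k)}(L/\eps)^{O(1)}=(n/\eps)^{O(1/\delta)}L^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $|z-1|<\delta$, then $|z\lambda_v|\le(1+\delta)(1-\delta)<1$. By Theorem~\ref{thm:LY}, the hypothesis of Theorem~\ref{thm:gap} holds.
\end{proof}

\begin{remark}
The algorithm of~\cite{LSS19} allows all $b_{uv}\in[-1,1]$. Theorems~\ref{thm:main} and~\ref{thm:gap}, read as statements about $f(1)$, extend to this range. The value $b_{uv}=0$ is permitted throughout our proofs, and~\eqref{eq:roots} persists by continuity. If $b_{uv}<0$, negating $b_{uv}$, $\lambda_u$ and $\lambda_v$ together leaves $f$ unchanged.
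\end{remark}

\subsection{Zero field}

For nonnegative fields, positivity of the coefficients of $f$ partly compensates for the lack of a zero-free disk around $1$.

\begin{lemma}\label{lem:fejer}
If $\lambda_v\in[0,1]$ for all $v$ and $k\ge2$, then
\[
0\le\log f(1)-\sum_{r=1}^{k}\Bigl(1-\frac rk\Bigr)a_r\le\frac{10n}{k}.
\]
\end{lemma}

\begin{proof}
The coefficients of $f$ are nonnegative. Hence the $a_r$ are real, and
\[
g(\theta)=\log f(1)-\log|f(e^{i\theta})|\ge0 .
\]
By~\eqref{eq:roots}, the function $\log|f(e^{i\theta})|$ is integrable with Fourier series $\sum_{r\ge1}a_r\cos r\theta$. Put $\rho=1-1/k$. The Fej\'er kernel of order $k$ is at most five times the Poisson kernel of radius $\rho$:
\[
0\le\frac{\sin^2(k\theta/2)}{k\sin^2(\theta/2)}\le\frac{5k}{1+4k^2\sin^2(\theta/2)}\le\frac{5(1-\rho^2)}{(1-\rho)^2+4\rho\sin^2(\theta/2)} .
\]
Multiplying by $g$ and averaging over $\theta$ gives
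\[
0\le\log f(1)-\sum_{r=1}^k\Bigl(1-\frac rk\Bigr)a_r\le5\bigl(\log f(1)-\log f(\rho)\bigr).
\]
Finally, $f(\rho)\ge\rho^nf(1)$ and $\log(1/\rho)\le2/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Apply Theorem~\ref{thm:coef} with $\eta=1/(2k^2)$, and evaluate $\sum_e\log\beta_e$ within $1/(2k)$. Add $\sum_{r\le k}(1-r/k)\hat a_r$ to the latter. By Lemma~\ref{lem:fejer}, the result is within $10n/k+1/k\le11n/k$ of $\log Z_G(\vbeta,\vlambda)$. For the last assertion, take $k$ to be a sufficiently large constant multiple of $\log n$.
\end{proof}

\begin{remark}
Improving the polynomial-time additive error from $O(n/\log n)$ to $O(n^{1-c})$, for any $c>0$, would already give an FPTAS at zero field: apply the improved algorithm to $O((n/\eps)^{1/c})$ disjoint copies of $G$.
\end{remark}

\begin{thebibliography}{FGW$^+$23}

\bibitem[Bar16]{Bar16}
A.~Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.

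\bibitem[BGPR22]{BGPR22}
P.~Buys, A.~Galanis, V.~Patel, and G.~Regts. Lee--Yang zeros and the complexity of the ferromagnetic Ising model on bounded-degree graphs. \emph{Forum of Mathematics, Sigma}, 10, 2022. arXiv:2006.14828.

\bibitem[FGW$^+$23]{FGWWY23}
W.~Feng, H.~Guo, C.~Wang, J.~Wang, and Y.~Yin. Towards derandomising Markov chain Monte Carlo. In \emph{FOCS}, 2023.

\bibitem[GK71]{GK71}
C.~Gruber and H.~Kunz. General properties of polymer systems. \emph{Communications in Mathematical Physics}, 22:133--161, 1971.

\bibitem[JS93]{JS93}
M.~Jerrum and A.~Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM Journal on Computing}, 22(5):1087--1116, 1993.

\bibitem[LSS19]{LSS19}
J.~Liu, A.~Sinclair, and P.~Srivastava. The Ising partition function: Zeros and deterministic approximation. \emph{Journal of Statistical Physics}, 174(2):287--315, 2019.

\bibitem[LSZ21]{LSZ21}
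D.~Lokshtanov, S.~Saurabh, and M.~Zehavi. Efficient computation of representative weight functions with applications to parameterized counting (extended version). In \emph{SODA}, 2021.

\bibitem[LY52]{LY52}
T.-D. Lee and C.-N. Yang. Statistical theory of equations of state and phase transitions. II. Lattice gas and Ising model. \emph{Physical Review}, 87(3):410--419, 1952.

\bibitem[Mia26]{Mia26}
T.~Miao. Near-linear-time sampling of the ferromagnetic Ising model at the tree uniqueness threshold. arXiv:2611.04786, 2026.

\bibitem[Pis81]{Pis81}
G.~Pisier. Remarques sur un r\'esultat non publi\'e de B.~Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle}, \'Ecole Polytechnique, 1980--1981.

\bibitem[PR17]{PR17}
V.~Patel and G.~Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. \emph{SIAM Journal on Computing}, 46(6):1893--1919, 2017.

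\bibitem[SS25]{SS25}
S.~Shao and K.~Shi. Zero-freeness is all you need: A Weitz-type FPTAS for the entire Lee--Yang zero-free region. arXiv:2509.06623, 2025.

\bibitem[Wei06]{Wei06}
D.~Weitz. Counting independent sets up to the tree threshold. In \emph{STOC}, pages 140--149, 2006.

\bibitem[YZ26]{YZ26}
Y.~Yin and X.~Zhang. Deterministic approximate counting beyond bounded degree. arXiv:2611.41741, 2026.

\end{thebibliography}

\end{document}
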